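\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\Lp}{\mathrm{Li}^{(p)}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tZ}{\widetilde{\mathcal{Z}}}
\newcommand{\ord}{\mathrm{ord}}

\title{Linear independence of cyclotomic $p$-adic multi-zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $p$-adic period conjecture predicts that the cyclotomic $p$-adic multi-zeta values of level $M$, of a fixed weight $k\geq d$ and of depth at most $d$ span a space whose dimension grows like $\varphi(M)^d$. We prove this growth for $d=1$ and $d=2$, for every prime $p$, every weight and almost all $M$, when the places above $p$ are taken together. In depth one we obtain the predicted asymptotic $\varphi(M)/2$, and in depth two the lower bound $\varphi(M)^2/16$. In weight two the latter bound holds for every $M$, at a single place, and over the algebraic numbers. As an application, the localisation at $p$ of $K_{2k-1}(\Q(\mu_M))\otimes\Q$ has a kernel of dimension $o(\varphi(M))$ for almost all $M$.
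\end{abstract}

\maketitle

\section{Introduction}

The theory of motives gives upper bounds for the dimensions of spaces of periods. These bounds are expected to reflect the truth, but one can seldom prove a lower bound of comparable size. A basic example is the unipotent fundamental group of $\mathbb{G}_m\setminus\mu_M$. Deligne and Goncharov \cite{DG} bounded the dimension of the space of its complex periods of weight $k$ by a number which is asymptotic to $(\varphi(M)/2)^k$ as $M$ grows.

For $p\nmid M$, the $p$-adic periods of this fundamental group are the cyclotomic $p$-adic multi-zeta values (or {\it cmv}'s)
$$
\zeta_p(s_d,\dots,s_1;i_d,\dots,i_1)\in K:=\Q_p(\zeta),\qquad s_j\geq 1,\quad 1\leq i_j\leq M,
$$
where $\zeta$ is a primitive $M$-th root of unity. The {\it depth} of such a value is $d$ and its {\it weight} is $\sum s_j$. \"Unver computed these values in \cite{U2} and \cite{U3}, with a view towards non-vanishing and transcendence results and towards the non-triviality of the associated Galois representations. Yamashita \cite{Ya} proved the $p$-adic analogue of the bound of Deligne and Goncharov, and formulated a $p$-adic period conjecture.

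Let $\cZ_{k,d}(M)\subseteq K$ be the $\Q$-span of the {\it cmv}'s of weight $k$ and depth at most $d$. Each {\it cmv} depends on the choice of $\zeta$. Letting $\zeta$ run through all primitive $M$-th roots of unity, we obtain a vector with $\varphi(M)$ entries, which records the period at all places of $\Q(\mu_M)$ above $p$. Let $\tZ_{k,d}(M)$ be the $\Q$-span of these vectors, again in weight $k$ and depth at most $d$. For both spaces the period conjecture predicts the dimension $\varphi(M)/2$ when $d=1$, $k\geq2$ and $M\geq3$, and growth like $\varphi(M)^d$ when $d\leq k$.

In weight one the {\it cmv}'s are logarithms of algebraic numbers, and Brumer's theorem \cite{Br} determines their linear relations over $\Qb$. In higher weight there are irrationality and linear independence theorems in depth one, due to Calegari \cite{Ca}, Sprang \cite{Sp}, Kawashima and Po\"els \cite{KP} and others, and there are the non-vanishing results of Jarossay \cite{Ja}. Depth one is also related to the non-vanishing of Dirichlet $L$-values modulo $p$. This was studied by Washington \cite{Wa1} and Sinnott \cite{Si} when $M$ runs through the powers of a fixed prime, and by Burungale and Sun \cite{BS} for more general $M$. We know of no lower bound in the literature, in any fixed weight, which grows faster than linearly in $M$.

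The paper is organised as follows. In \S2 we study the values of the $p$-adic polylogarithm at roots of unity. For almost all $M$, if these values satisfied many rational relations, then they would satisfy a very short relation. Lemma \ref{short} rules this out by converting a short relation into a rational function over $\overline{\mathbb{F}}_p$ with more zeros than poles. In \S3 we use a theorem of Waldschmidt and Roy to show that multiplying {\it any} space of dimension $x$ by $r$ independent logarithms gives a space of dimension at least $x(r+1-x)$. In \S4 we apply this to the space of polylogarithms from \S2, and obtain our main result. Here and below, ``almost all'' refers to natural density.

\begin{theorem}\label{main}
Let $p$ be a prime, and let $M\geq3$ be prime to $p$.

{\rm (i)} The cmv's of weight two span a $\Qb$-subspace of $\Qb_p$ of dimension at least $\varphi(M)^2/16$.

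{\rm (ii)} There is a set $\mathcal{M}_p$, containing almost all integers prime to $p$ and almost all primes, such that for $M\in\mathcal{M}_p$ and every $k\geq2$,
\begin{align}
\Big(1-\frac{1}{\log\log M}\Big)\frac{\varphi(M)}{2}&\leq\dim\tZ_{k,1}(M)\leq\frac{\varphi(M)}{2},\label{one}\\
\frac{\varphi(M)^2}{16}&\leq\dim\tZ_{k,2}(M)\leq kM^2.\label{two}
\end{align}

{\rm (iii)} For every $M$, the inequalities \eqref{two} hold for all but $O_p(\log M)$ weights $k$.

The lower bounds in {\rm (ii)} and {\rm (iii)}, divided by the number of places of $\Q(\mu_M)$ above $p$, hold for $\cZ_{k,d}(M)$. In particular they hold unchanged if $p$ is a primitive root modulo $M$.
\end{theorem}

Thus in weight two the motivic upper bound is correct up to a factor $4+o(1)$. The two sides of \eqref{two} have the same order of magnitude in $M$ as long as $M/\varphi(M)$ is bounded, which is the case outside a set of arbitrarily small density. Through $p$-adic Hodge theory we deduce the following statement on Galois representations.

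\begin{corollary}\label{galois}
For $M\in\mathcal{M}_p$ and every $k\geq2$, the kernel of the map
$$
K_{2k-1}(\Q(\mu_M))\otimes\Q\longrightarrow\bigoplus_{\mathfrak{p}|p}H^1(\Q(\mu_M)_{\mathfrak{p}},\Q_p(k))
$$
has dimension at most $1/\log\log M$ times that of its source.
\end{corollary}

We close by saying what is not proved. The method does not give the predicted growth in depth three or more, because $x(r+1-x)$ is at most $(r+1)^2/4$. It does not give the transcendence of any specified {\it cmv} of weight greater than one. The corollary concerns $\Q$-linear relations, so it does not bound the kernel after tensoring with $\Q_p$.

\section{$p$-adic polylogarithms at roots of unity}

Fix a prime $p$, an integer $M\geq3$ prime to $p$, and a primitive $M$-th root of unity $\zeta\in\Qb_p$. Put $K=\Q_p(\zeta)$ and $G=(\Z/M)^\times$. We let $\Qb$ be the algebraic closure of $\Q$ in $\Qb_p$, and all characters take their values in $\Qb$. The letters $l$ and $q$ denote primes, and $\nu(n)$ is the number of distinct prime factors of $n$.

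Let $\Li_k$ be Coleman's $p$-adic polylogarithm \cite{Co}. For $k\geq1$ and a root of unity $\xi$ of order prime to $p$, with $\xi\neq1$ if $k=1$, put
$$
\Lp_k(\xi):=\Li_k(\xi)-p^{-k}\Li_k(\xi^p).
$$
The inversion and distribution relations \cite[Propositions 6.1 and 6.4, Corollary 7.1a]{Co} give
\begin{equation}\label{rel}
\Lp_k(\xi^{-1})=(-1)^{k-1}\Lp_k(\xi),\qquad \sum_{\eta^l=\xi}\Lp_k(\eta)=l^{1-k}\Lp_k(\xi)\quad(l\neq p).
\end{equation}
For $\xi\neq1$ we have Coleman's integral formula (see \cite[Proposition 2.1]{Be2})
\begin{equation}\label{int}
\Lp_k(\xi)=\int_{\Z_p^\times}t^{-k}\,d\mu_\xi(t),\qquad \mu_\xi(a+p^n\Z_p)=\frac{\xi^a}{1-\xi^{p^n}}\quad(0\leq a<p^n).
\end{equation}
It shows that the frobenius automorphism sends $\Lp_k(\xi)$ to $\Lp_k(\xi^p)$. Since $\mu_\xi$ takes integral values, it also shows that
\begin{equation}\label{cong}
\Lp_k(\xi)\equiv F_k(\xi)\pmod p,\qquad\text{where}\quad F_k(z):=\frac{1}{1-z^p}\sum_{0<n<p}\frac{z^n}{n^k}.
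\end{equation}
Modulo $p$, the numerator of $F_k$ is non-zero of degree less than $p$, and the denominator is $(1-z)^p$. So the reduction of $F_k$ has a pole at $z=1$ and no other pole.

\begin{definition}
For $\xi\in\mu_M$ as above, let $[\xi]_k:=(\Lp_k(\xi^a))_{a\in G}\in K^G$. Let $P_k\subseteq K^G$ be the $\Q$-span of the vectors $[\zeta^h]_k$ for $h\in G$. For a character $\chi$ of $G$, let
$$
\Lambda_k(\chi):=\sum_{h\in G}\chi(h)\Lp_k(\zeta^h).
$$
\end{definition}

Note that for $a\in G$,
\begin{equation}\label{twist}
\sum_{h\in G}\chi(h)\Lp_k(\zeta^{ah})=\chi(a)^{-1}\Lambda_k(\chi).
\end{equation}

\begin{lemma}\label{count}
{\rm (i)} We have $\dim P_k\leq\varphi(M)/2$. If $k\geq2$, then $[\xi]_k\in P_k$ for every $\xi\in\mu_M$.

{\rm (ii)} The dimension of $P_k$ is at least the number of characters of $G$ which are conjugate over $\Q$ to a character $\chi$ with $\Lambda_k(\chi)\neq0$.
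\end{lemma}

\begin{proof}
(i) The inequality follows from the inversion relation. For the second statement we use descending induction on the order $N$ of $\xi$. If $N<M$, choose $l$ with $Nl|M$. By \eqref{rel}, $l^{1-k}[\xi]_k=\sum_{\eta^l=\xi}[\eta]_k$. If $l|N$, then every $\eta$ has order $Nl$ and we are done. If $l\nmid N$, then exactly one $\eta$ has order $N$, say $\tau(\xi)$, and the others have order $Nl$. Hence $l^{1-k}[\xi]_k-[\tau(\xi)]_k\in P_k$ for all $\xi$ of order $N$. Since $\tau$ is a permutation of these roots of unity, $\tau^n$ is the identity for some $n\geq1$. Therefore $(l^{n(1-k)}-1)[\xi]_k\in P_k$.

(ii) Let $c:G\to\Q$ satisfy $\sum_hc(h)[\zeta^h]_k=0$. Multiply the $a$-th coordinate by $\chi(a)$ and sum over $a$. By \eqref{twist} we get $\hat c(\chi)\Lambda_k(\chi)=0$, where $\hat c(\chi):=\sum_hc(h)\chi(h)^{-1}$. If $\Lambda_k(\chi)\neq0$, then $\hat c$ vanishes at $\chi$. As $c$ has rational values, $\hat c$ then vanishes at all conjugates of $\chi$. The linear forms $c\mapsto\hat c(\chi)$ are independent over $\Qb$, and the statement follows.
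\end{proof}

The next lemma is the main step in depth one. The use of rational functions in characteristic $p$ to prove non-vanishing comes from Sinnott \cite{Si}. Here we keep the degree of the rational function small by simultaneous approximation at one prime factor of $M$.

\begin{lemma}\label{short}
Let $k\geq1$ and $M=qM'$, with $q$ an odd prime not dividing $M'$. Let $S=-S$ be a non-empty subset of $G$ whose image in $(\Z/q)^\times$ has at most $n$ elements, and assume that
$$
(p|S|)^n<q.
$$
Let $c(h)$, for $h\in S$, be roots of unity with $c(-h)=(-1)^{k-1}c(h)$. Then
$$
\sum_{h\in S}c(h)\Lp_k(\xi^h)\neq0
$$
for some primitive $M$-th root of unity $\xi$.
\end{lemma}

\begin{proof}
Put $Q=p|S|\geq4$. By Dirichlet's box principle there is an integer $t$ with $1\leq t\leq Q^n<q$, and there are integers $b_h$ for $h\in S$, such that
$$
b_h\equiv th\pmod q,\qquad |b_h|<q/Q.
$$
Then $b_h\neq0$ and $b_{-h}=-b_h$. So $S^+:=\{h\in S\,|\,b_h>0\}$ contains exactly one element of each pair $\pm h$.

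Suppose that the sum in the statement vanishes for all primitive $\xi$. By \eqref{rel} its terms for $h$ and $-h$ are equal, so the sum over $S^+$ vanishes as well. Fix a primitive $M'$-th root of unity $\eta$ and take $\xi=\eta z^t$, where $z$ is a primitive $q$-th root of unity. Then $\xi^h=\eta^hz^{b_h}$. We now reduce modulo the maximal ideal, keeping the same notation. By \eqref{cong}, the rational function
$$
R(z):=\sum_{h\in S^+}c(h)F_k(\eta^hz^{b_h})\in\overline{\mathbb{F}}_p(z)
$$
vanishes at the $q-1$ primitive $q$-th roots of unity. When it is written over the denominator $\prod_{h\in S^+}(1-\eta^hz^{b_h})^p$, its numerator has degree less than
$$
\sum_{h\in S^+}pb_h<p\,|S^+|\,q/Q=q/2.
$$
Therefore $R=0$.

We get a contradiction by finding a pole of $R$. Let $m\geq1$ be the order of the pole of $F_k$ at $1$. For $h\in S^+$ write $b_h=d_hp^{j_h}$ with $p\nmid d_h$. The poles of the $h$-th term of $R$ are the solutions of $\eta^hz^{b_h}=1$, and each has order $mp^{j_h}$. This equation can be rewritten as $z^{d_h}=\eta_h$, where $\eta_h$ is a primitive $M'$-th root of unity.

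Choose $h\in S^+$ such that $(d_h,j_h)$ is maximal in the lexicographic order. Since $(\Z/M'd_h)^\times\to(\Z/M')^\times$ is surjective, the equation $z^{d_h}=\eta_h$ has a solution $z_0$ of order exactly $M'd_h$. Suppose that $z_0$ is also a pole of the term indexed by $h'\neq h$. Then $z_0^{M'd_{h'}}=1$, so $d_h|d_{h'}$. By maximality, $d_{h'}=d_h$ and $j_{h'}\leq j_h$. If $j_{h'}=j_h$, then $b_{h'}=b_h$ and hence also $\eta^{h'}=\eta^h$. These give $h'\equiv h$ modulo $q$ and modulo $M'$, which is excluded. So $j_{h'}<j_h$. Thus the pole of the $h$-th term at $z_0$ has larger order than that of any other term, and $R\neq0$.
\end{proof}

We now describe the levels to which we will apply the lemma.

\begin{definition}\label{adm}
Let $\mathcal{M}_p$ be the set of integers $M$ prime to $p$, with $\log\log M\geq2$, for which there exist an odd prime $q$ dividing $M$ exactly once, and a factorisation $\varphi(M)=uv$ with $v$ odd, squarefree and prime to $u$, such that:

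(a) $\varphi(v)/v\geq1-1/\log\log M$;

(b) $(p\,u\,2^{\nu(v)})^n<q$, where $n:=\gcd(u,q-1)\cdot2^{\nu(q-1)}$.
\end{definition}

\begin{proposition}\label{depthone}
If $M\in\mathcal{M}_p$, then for every $k\geq1$,
$$
\dim P_k\geq\Big(1-\frac{1}{\log\log M}\Big)\frac{\varphi(M)}{2}.
$$
\end{proposition}

\begin{proof}
Write $G=U\times V$ with $|U|=u$ and $|V|=v$. Then $V$ is cyclic and $-1\in U$. Let $\alpha$ be one of the $u/2$ characters of $U$ with $\alpha(-1)=(-1)^{k-1}$. We claim that $\Lambda_k(\alpha\beta)\neq0$ for some faithful character $\beta$ of $V$.

For each $l|v$ choose $h_l\in V$ of order $l$. Let $S$ be the set of elements $a\prod_{l\in I}h_l$, where $a\in U$ and $I$ is a set of prime factors of $v$. These $u\,2^{\nu(v)}$ elements are distinct. Define $c:G\to\Qb$ by
$$
c\Big(a\prod_{l\in I}h_l\Big):=(-1)^{|I|}\alpha(a),
$$
and by $c=0$ outside $S$. Then $\hat c(\chi)=0$ unless $\chi=\alpha\beta$ for a character $\beta$ of $V$, and
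$$
\hat c(\alpha\beta)=u\prod_{l|v}\big(1-\beta(h_l)^{-1}\big).
$$
By Fourier inversion, $c$ is a linear combination of the characters $\alpha\beta$ with $\beta$ faithful. If the claim were false, then \eqref{twist} would give
$$
\sum_{h\in S}c(h)\Lp_k(\zeta^{ah})=0\qquad\text{for all }a\in G.
$$
The image of $U$ in $(\Z/q)^\times$ has order dividing $\gcd(u,q-1)$, and the image of $h_l$ is trivial unless $l|(q-1)$. So the image of $S$ has at most $n$ elements. In view of condition (b), this contradicts Lemma \ref{short}, and the claim is proved.

Since $u$ and $v$ are coprime, the $\varphi(v)$ characters $\alpha\beta$ with $\alpha$ fixed and $\beta$ faithful are conjugate over $\Q$. Lemma \ref{count} (ii) now gives $\dim P_k\geq u\varphi(v)/2$, and we conclude by condition (a).
\end{proof}

\begin{proposition}\label{density}
The set $\mathcal{M}_p$ contains almost all primes, and almost all integers prime to $p$.
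\end{proposition}

\begin{proof}
We use the following three classical facts. By a theorem of Erd\H{o}s \cite{Er}, $\nu(q-1)\leq1.1\log\log q$ for almost all primes $q$. The Brun--Titchmarsh inequality gives
\begin{equation}\label{BT}
\pi(x;m,1)\ll\frac{\pi(x)}{\varphi(m)}\quad(m\leq\sqrt x),\qquad\sum_{\substack{q\leq x\\ q\equiv1\ (m)}}\frac1q\ll\frac{\log\log x}{\varphi(m)}\quad(m\geq2).
\end{equation}
By Dickman's theorem, the proportion of integers up to $X$ with no prime factor greater than $X^\epsilon$ tends to a limit $\rho(1/\epsilon)$, and this limit tends to $0$ with $\epsilon$.

Fix $0<\epsilon<1$, let $X\to\infty$, and put $y=\log\log X$. Let $s(m)$ be the largest divisor of $m$ whose prime factors are all at most $y^4$. For $M\leq X$ we take $u=s(\varphi(M))$ and $v=\varphi(M)/u$.

We begin with primes. Call $q$ {\it typical} if
$$
\nu(q-1)\leq1.1y,\qquad s(q-1)\leq e^{y/20},\qquad(q-1)/s(q-1)\text{ is squarefree}.
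$$
Let $X^\epsilon\leq x\leq X$. Using \eqref{BT} for moduli $m\leq\sqrt x$, and the trivial bound $x/m$ for larger moduli, we find
\begin{align*}
\sum_{q\leq x}\log s(q-1)=\sum_{l\leq y^4}\sum_{j\geq1}\pi(x;l^j,1)\log l&\ll\pi(x)\log y+y^4\sqrt x,\\
\sum_{l>y^4}\pi(x;l^2,1)&\ll\pi(x)y^{-4}+x^{3/4}.
\end{align*}
Together with the theorem of Erd\H{o}s, these show that all but $o(\pi(x))$ primes up to $x$ are typical, uniformly in $x$. By partial summation, the sum of $1/q$ over the atypical primes in $(X^\epsilon,X]$ is $o(1)$.

Next we show that all but $o(X)$ integers $M\leq X$ satisfy
\begin{equation}\label{anatomy}
\nu(v)\leq y^3,\qquad\log u\leq y^2,\qquad v\text{ is squarefree}.
\end{equation}
We have $\ord_l\varphi(M)\leq\ord_lM+\sum_{q|M}\ord_l(q-1)$. So by \eqref{BT} the mean of $\ord_l\varphi(M)$ over $M\leq X$ is $O(y/l)$. It follows that the mean of $\nu(v)$ is $O(y^2)$ and the mean of $\log u$ is $O(y\log y)$. This gives the first two conditions. If $l^2|\varphi(M)$, then $M$ is divisible by $l^2$, or by a prime $\equiv1\pmod{l^2}$, or by two primes $\equiv1\pmod l$. By \eqref{BT} this happens for $O(Xy^2/l^2)$ integers $M\leq X$. Summing over $l>y^4$ gives the third condition.

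Consequently, with at most $(\rho(1/\epsilon)+o(1))X$ exceptions, an integer $M\leq X$ satisfies \eqref{anatomy} and is divisible exactly once by a typical prime $q>X^\epsilon$. Every typical prime $M=q$ in $(X^\epsilon,X]$ has the same properties. Let $M$ have these properties and let $X$ be large. Then $v$ is odd and prime to $u$, and
$$
\frac{\varphi(v)}{v}\geq1-\frac{\nu(v)}{y^4}\geq1-\frac1y\geq1-\frac{1}{\log\log M}.
$$
Moreover $n=s(q-1)2^{\nu(q-1)}\leq(\log X)^{0.82}$, because $1/20+1.1\log2<0.82$. Hence
$$
n\log\big(p\,u\,2^{\nu(v)}\big)\leq(\log X)^{0.82}(\log p+y^2+y^3)<\epsilon\log X<\log q.
$$
So $M\in\mathcal{M}_p$, provided that $p\nmid M$. Letting $\epsilon\to0$ finishes the proof.
\end{proof}

For an arbitrary level we can instead bound the number of exceptional weights. This is a standard argument with Iwasawa power series, which we include for completeness. Let $\delta_k$ be the number of characters $\chi$ of $G$ with $\chi(-1)=(-1)^{k-1}$ and $\Lambda_k(\chi)=0$. By Lemma \ref{count} (ii), $\dim P_k\geq\varphi(M)/2-\delta_k$.

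\begin{proposition}\label{weights}
We have $\sum_{k\geq1}\delta_k=O_p(\varphi(M)\log M)$. In particular, $\dim P_k\geq\varphi(M)/4$ for all but $O_p(\log M)$ values of $k\geq1$.
\end{proposition}

\begin{proof}
Use \eqref{int} to define $\Lambda_k(\chi)$ for all $k\in\Z$. Let $w=\mathrm{lcm}(2,p-1)$ and $\gamma=1+2p$. For $t\in\Z_p^\times$ write $t^{-w}=\gamma^{\lambda(t)}$ with $\lambda(t)\in\Z_p$. It suffices to treat the weights $k=wj-m$, for a fixed $m$ with $1\leq m\leq w$. The relevant characters are then those with $\chi(-1)=(-1)^{m+1}$. We have $\Lambda_{wj-m}(\chi)=f_\chi(\gamma^j-1)$, where
$$
f_\chi(T):=\sum_{h\in G}\chi(h)\int_{\Z_p^\times}t^m(1+T)^{\lambda(t)}\,d\mu_{\zeta^h}(t)\in\Z_p[\zeta,\chi][[T]].
$$
If $f_\chi$ has $n$ distinct zeros in $p\Z_p$, then factoring them out shows that $p^n$ divides $f_\chi(0)$. So the sum of the $\delta_k$ in question is at most $\ord_pD$, where $D:=\prod_\chi\Lambda_{-m}(\chi)$ and the product is over the relevant characters.

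The moments of $\mu_\xi$ are given by $\Lp_{-m}(\xi)=\Li_{-m}(\xi)-p^m\Li_{-m}(\xi^p)$, where
$$
\Li_{-m}(z)=\Big(z\frac{d}{dz}\Big)^m\frac{z}{1-z}\in(1-z)^{-m-1}\Z[z].
$$
Hence $M^{m+1}\Lambda_{-m}(\chi)$ is an algebraic integer. Embed $\Qb$ in $\mathbb{C}$ so that $\zeta=e^{2\pi i/M}$. The formula $\Li_{-m}(e^{2\pi ix})=m!(-2\pi i)^{-m-1}\sum_{n\in\Z}(x+n)^{-m-1}$ gives
$$
\Lambda_{-m}(\chi)=2\,m!\,\big(1-p^m\chi(p)^{-1}\big)\Big(\frac{-M}{2\pi i}\Big)^{m+1}\prod_{l\nmid M}\big(1-\chi(l)l^{-m-1}\big)^{-1}.
$$
This is non-zero and of absolute value $O_p(M^{m+1})$. By \eqref{twist}, an automorphism of $\Qb$ which sends $\zeta$ to $\zeta^a$ multiplies $D$ by $\prod_\chi\chi(a)^{-1}=\pm1$. Therefore $M^{(m+1)\varphi(M)}D^2$ is a non-zero rational integer, and the logarithm of its absolute value is $O_p(\varphi(M)\log M)$. This bounds $\ord_pD$.
\end{proof}

\section{Products with $p$-adic logarithms}

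We need two results from transcendence theory. The first is Brumer's theorem \cite{Br}: $p$-adic logarithms of algebraic numbers which are linearly independent over $\Q$ are linearly independent over $\Qb$.

To state the second, let $N$ be an $m\times n$ matrix with entries in $\Qb_p$, where $m,n>0$. Let $\theta(N)$ be the minimum of the ratios $n'/m'$, taken over all $0<m'\leq m$ and $0\leq n'\leq n$ for which there are $P\in\mathrm{GL}_m(\Qb)$ and $Q\in\mathrm{GL}_n(\Qb)$ such that
\begin{equation}\label{block}
PNQ=\begin{pmatrix}N'&0\\ *&*\end{pmatrix},\qquad N'\text{ of size }m'\times n'.
\end{equation}

\begin{theorem}[{Waldschmidt \cite{Wal}, Roy \cite[Corollary 1]{Ro}}]\label{roy}
If the entries of $N$ are $\Qb$-linear combinations of $p$-adic logarithms of algebraic numbers, then
$$
\mathrm{rank}\,N\geq\frac{\theta(N)}{1+\theta(N)}\,m.
$$
\end{theorem}

Let $F$ be a number field. Let $\Gamma\subseteq F^\times\otimes\Q$ be a subspace of dimension $r$, spanned by elements which are units at all places above $p$. Let $\Sigma$ be a non-empty set of embeddings of $F$ in $\Qb_p$. For $\sigma\in\Sigma$, the map $\log_\sigma:=\log\circ\,\sigma$ is injective on $\Gamma$, since a $p$-adic unit with logarithm zero is a root of unity. By Brumer's theorem, its linear extension to $\Qb\otimes\Gamma$ is also injective.

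For a single embedding, the next proposition is a reformulation of known bounds for the space of vectors of logarithms lying on a hyperplane, which go back to Emsalem \cite{Em}, Waldschmidt and Roy \cite{Ro}. We need it for several embeddings at once. What matters for us is that nothing is assumed about the arithmetic nature of the elements of $A$.

\begin{proposition}\label{product}
Let $E$ be $\Q$ or $\Qb$, and let $A\subseteq\Qb_p^{\,\Sigma}$ be an $E$-subspace of dimension $x\geq1$. Then the vectors
$$
(a_\sigma\log_\sigma\gamma)_{\sigma\in\Sigma},\qquad a\in A,\quad\gamma\in\Gamma,
$$
span an $E$-vector space of dimension at least $x(r+1-x)$.
\end{proposition}

\begin{proof}
Let $Y$ be the kernel of the multiplication map $A\otimes_\Q\Gamma\to\Qb_p^{\,\Sigma}$. Its source has dimension $xr$ over $E$, so we have to show that $\dim_EY\leq x(x-1)$. Suppose that this is false.

Put $\overline A=\Qb\otimes_EA$ and $\overline Y=\Qb\otimes_EY\subseteq\overline A\otimes_\Q\Gamma$. Let $\pi_\sigma:\overline A\to\Qb_p$ be the $\Qb$-linear extension of $a\mapsto a_\sigma$. For a $\Qb$-subspace $B\subseteq\overline A$, put $Y_B=\overline Y\cap(B\otimes_\Q\Gamma)$. Call $B$ {\it large} if
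$$
\dim Y_B>(x-1)\dim B.
$$
By our assumption $\overline A$ is large, while the zero subspace is not. Let $B$ be a large subspace of minimal dimension. We claim that $\pi_\sigma(B)=0$ for every $\sigma\in\Sigma$.

Choose bases $b_1,\dots,b_m$ of $B$ and $y_1,\dots,y_n$ of $Y_B$. Write $y_j=\sum_ib_i\otimes\gamma_{ij}$ with $\gamma_{ij}\in\Qb\otimes\Gamma$, and let $N=(\log_\sigma\gamma_{ij})$. Consider a decomposition \eqref{block}. Since $\log_\sigma$ is injective on $\Qb\otimes\Gamma$, the matrix $P(\gamma_{ij})Q$ has the same block of zeros. This means that there is a subspace $B'\subset B$ of dimension $m-m'$ with $\dim Y_{B'}\geq n-n'$. By minimality $B'$ is not large, so
$$
n-n'\leq(x-1)(m-m').
$$
As $n>(x-1)m$, we obtain $n'>(x-1)m'$. Therefore $\theta(N)>x-1\geq m-1$, and Theorem \ref{roy} gives $\mathrm{rank}\,N>m-1$. So the rows of $N$ are linearly independent over $\Qb_p$. On the other hand, $y_j\in\overline Y$ implies that
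$$
\sum_i\pi_\sigma(b_i)\log_\sigma\gamma_{ij}=0\qquad\text{for all }j.
$$
Hence all $\pi_\sigma(b_i)$ vanish, which proves the claim.

If $E=\Qb$, the claim says that $B=0$, which is a contradiction. If $E=\Q$, let $\mathrm{Gal}(\Qb/\Q)$ act on $\overline A=\Qb\otimes A$ through the first factor. The induced action on $\overline A\otimes\Gamma$ preserves $\overline Y$. So each conjugate of $B$ is again large of minimal dimension, and is killed by every $\pi_\sigma$. The sum of these conjugates is non-zero and Galois stable, so it contains a non-zero element of $A$. All coordinates of this element vanish, which is again a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Cyclotomic $p$-adic multi-zeta values}
We follow the notation of \cite[\S2.2.3]{U2} and \cite[\S3.1]{U3}. The crystalline frobenius, applied to the canonical de Rham path from $0$ to $1$, defines a group-like element $g\in K\langle\langle e_0,\dots,e_M\rangle\rangle$. Here $e_0$ corresponds to the point $0$, and $e_i$ to the point $\zeta^i$ for $1\leq i\leq M$. Writing $g[e^I]$ for the coefficient of a monomial $e^I$, the {\it cmv}'s are given by
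$$
g[e_0^{s_d-1}e_{i_d}\cdots e_0^{s_1-1}e_{i_1}]=p^{\sum s_j}\zeta_p(s_d,\dots,s_1;i_d,\dots,i_1).
$$
For $a\in G$, let $e^{aI}$ be obtained from $e^I$ by fixing $e_0$ and replacing $e_i$ with $e_{ai}$ for $1\leq i\leq M$, where $ai$ is taken in $\{1,\dots,M\}$ modulo $M$. This is the effect of replacing $\zeta$ with $\zeta^a$. Put
$$
\tilde g[e^I]:=(g[e^{aI}])_{a\in G}\in K^G.
$$
Then $\tZ_{k,d}(M)$ is spanned by the $\tilde g[e^I]$, where $e^I$ runs through the monomials of the above form with weight $k$ and depth at most $d$.

The values of depth one were computed in \cite[\S4]{U2}. For $1\leq i<M$, let $\xi_i\in\mu_M$ be defined by $\xi_i^p=\zeta^{-i}$. In terms of \eqref{int}, the result is $g[e_0^{k-1}e_i]=p^k\Lp_k(\xi_i)$, so that
\begin{equation}\label{cmv}
\tilde g[e_0^{k-1}e_i]=p^k[\xi_i]_k.
\end{equation}
For $k\geq2$, the remaining value $g[e_0^{k-1}e_M]$ is a rational multiple of $\Li_k(1)$; see \cite{U1} and \cite{Fu}. Lemma \ref{count} (i) therefore gives
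\begin{equation}\label{equal}
\tZ_{k,1}(M)=P_k\qquad(k\geq2).
\end{equation}

Let $\Gamma\subseteq\Q(\zeta)^\times\otimes\Q$ be spanned by the elements $1-\xi$, for $1\neq\xi\in\mu_M$. It contains a group of units of rank $\varphi(M)/2-1$ by \cite[Theorem 8.3]{Wa2}. It also contains the non-unit $1-\xi$, for $\xi$ of prime order. Hence
$$
r:=\dim\Gamma\geq\varphi(M)/2.
$$
For $a\in G$, let $\sigma_a$ be the automorphism of $\Q(\zeta)$ that sends $\zeta$ to $\zeta^a$. We also view it as an embedding in $\Qb_p$. Since $\Li_1(z)=-\log(1-z)$, equation \eqref{cmv} for $k=1$ reads
\begin{equation}\label{logs}
\tilde g[e_i]=(\log_{\sigma_a}\gamma_i)_{a\in G},\qquad\gamma_i:=\frac{1-\xi_i^p}{(1-\xi_i)^p}.
\end{equation}
The element $\gamma_i$ is the image of $1-\xi_i$ under the endomorphism $\sigma_p-p$ of $\Gamma$. This endomorphism is invertible because $\sigma_p$ has finite order. So the $\gamma_i$ span $\Gamma$.

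Since $g$ is group-like, $g[e_0^{k-2}e_i]\,g[e_j]$ is the sum of the coefficients of the shuffles of $e_0^{k-2}e_i$ and $e_j$. These monomials have weight $k$ and depth two, and none of them ends in $e_0$. The same holds in each coordinate of $\tilde g$. Combining this with \eqref{cmv} and \eqref{logs}, we find that for $k\geq2$,
\begin{equation}\label{incl}
(b_a\log_{\sigma_a}\gamma)_{a\in G}\in\tZ_{k,2}(M)\qquad\text{for all }b\in P_{k-1},\ \gamma\in\Gamma.
\end{equation}

\subsection{Proof of Theorem \ref{main}}
Put $x=\lceil\varphi(M)/4\rceil$. Then $x\leq r$ and $r+1-x>\varphi(M)/4$, so
$$
x(r+1-x)\geq\varphi(M)^2/16.
$$

(i) By \eqref{logs} and Brumer's theorem, the numbers $g[e_i]$ for $1\leq i<M$ span a $\Qb$-vector space of dimension $r$. Let $A$ be a subspace of it of dimension $x$. By the shuffle formula, the products of elements of $A$ with logarithms of elements of $\Gamma$ lie in the $\Qb$-span of the {\it cmv}'s of weight two. Now apply Proposition \ref{product} with $E=\Qb$ and $\Sigma=\{\sigma_1\}$.

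(ii) The set $\mathcal{M}_p$ of Definition \ref{adm} has the required density by Proposition \ref{density}. The inequalities \eqref{one} follow from \eqref{equal}, Lemma \ref{count} (i) and Proposition \ref{depthone}. The upper bound in \eqref{two} holds because there are $(k-1)M^2+M$ values of weight $k$ and depth at most two.

For the lower bound, Proposition \ref{depthone} and $\log\log M\geq2$ give
\begin{equation}\label{quarter}
\dim P_{k-1}\geq\varphi(M)/4.
\end{equation}
So $P_{k-1}$ has a $\Q$-subspace $A$ of dimension $x$. Apply Proposition \ref{product} with $E=\Q$ and $\Sigma=\{\sigma_a\,|\,a\in G\}$. By \eqref{incl}, we get $\dim\tZ_{k,2}(M)\geq x(r+1-x)$.

(iii) The proof of \eqref{two} used the hypothesis $M\in\mathcal{M}_p$ only through \eqref{quarter}. By Proposition \ref{weights}, for any $M$ this inequality holds for all but $O_p(\log M)$ weights.

It remains to prove the last assertion. Let $e$ be the index in $G$ of the subgroup generated by $p$, which is the number of places above $p$. Our lower bounds were proved for $P_k$ and for the span of the vectors \eqref{incl}. If $b$ lies in either space, then $b_{pa}$ is the image of $b_a$ under the frobenius automorphism of $K$. So $b$ is determined by its coordinates at $e$ coset representatives. Each coordinate of an element of $\tZ_{k,d}(M)$ lies in $\cZ_{k,d}(M)$. Hence the two spaces inject into $\cZ_{k,1}(M)^e$ and $\cZ_{k,2}(M)^e$ respectively. This completes the proof of the theorem. \qed

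\subsection{Proof of Corollary \ref{galois}}
By Borel's theorem \cite{Bo}, $K_{2k-1}(\Q(\zeta))\otimes\Q$ has dimension $\varphi(M)/2$. Let
$$
\mathrm{reg}:K_{2k-1}(\Q(\zeta))\otimes\Q\to K^G
$$
be the map whose $a$-th coordinate is the syntomic regulator at the embedding $\sigma_a$. By \cite[Theorem 1.12]{BdJ}, which extends a result of Gros, Beilinson's cyclotomic element $c_k(\xi)$ attached to a primitive $M$-th root of unity $\xi$ satisfies
$$
\mathrm{reg}(c_k(\xi))=\pm(k-1)!\,(\Li_k(\xi^a))_{a\in G}.
$$
So the image of $\mathrm{reg}$ contains $P_k$. By Proposition \ref{depthone}, its kernel has dimension at most $\varphi(M)/(2\log\log M)$.

At each place above $p$, the \'etale regulator is the composite of the syntomic regulator with the Bloch--Kato exponential \cite[\S9]{Be1}. For $k\geq2$ this exponential is an isomorphism from $K$ onto $H^1(K,\Q_p(k))$ \cite[Example 3.9]{BK}. Hence the map in the corollary has the same kernel as $\mathrm{reg}$. \qed

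\end{document}
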